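# Quantum sorting takes $n\ln n/(2\pi)$ comparisons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the leading constant in the quantum comparison complexity of sorting. For every fixed error probability in $(0,1)$, and for zero-error algorithms, sorting $n$ keys takes $(1+o(1))\,n\ln n/(2\pi)$ comparisons. This is half the cost of inserting the keys by optimal quantum ordered search. We also answer two questions of Carolan and Childs on ordered search: its bounded-error constant is $1/\pi$ for every fixed error, and its exact complexity is not $\frac1\pi\ln n+O(1)$. The starting point is the discrete dilation symmetry that Kalvoda and Šťovíček used to diagonalize the Hilbert matrix.

## 1. Results

The input consists of distinct keys $y_1,\dots,y_n$. A comparison multiplies the basis state $|i,j,\text{workspace}\rangle$ by $\operatorname{sgn}(y_i-y_j)$. When $i=j$ it does nothing, and we call it a null query. This is equivalent to the usual bit-flip oracle. Input-independent operations are free.

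### Previous results

Høyer, Neerbek and Shi [HNS, Theorem 2] proved in 2001 that sorting with error $\varepsilon\le1/2$ requires
$$\bigl(1-2\sqrt{\varepsilon(1-\varepsilon)}\bigr)\frac{n}{2\pi}(H_n-1)$$
comparisons, where $H_n$ is the harmonic number.

The upper bounds come from repeated ordered search, beginning with Farhi, Goldstone, Gutmann and Sipser [FGGS]. Carolan and Childs [CC] recently gave an exact algorithm for ordered search with $\frac1\pi\ln n+o(\log n)$ queries, which is optimal to leading order. It yields sorting with $(1+o(1))\frac1\pi n\ln n$ comparisons.

To my knowledge these are the best previous bounds for sorting. They differ by a factor of 2 as $\varepsilon\to0$, and by a factor of about 35 at $\varepsilon=1/3$.

For ordered search with error $\varepsilon$, [HNS] gives the lower bound $(1-2\sqrt{\varepsilon(1-\varepsilon)})(H_n-1)/\pi$. Ambainis [A] proved a bounded-error lower bound of $\frac1{12}\log_2n-O(1)$. Carolan and Childs ask for the correct $\varepsilon$-dependent constant. They also ask whether the exact complexity is $\frac1\pi\ln n+O(1)$.

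### New results

**Theorem 1 (sorting).**

(a) There is a quantum sorting algorithm that makes at most
$$\frac{n\ln n}{2\pi}+O(n\log\log n)$$
comparisons. It never outputs a wrong order, and on every input it gives up with probability $O(1/\log n)$. There is also an always-correct algorithm whose expected number of comparisons obeys the same bound.

(b) For every fixed $p>0$, sorting with success probability at least $p$ requires $\frac{n\ln n}{2\pi}-O_p(n)$ comparisons.

An always-correct algorithm of expected cost $\mu$, stopped after $(1+\delta)\mu$ comparisons, succeeds with probability at least $\delta/(1+\delta)$. So (b) also gives the matching leading constant for zero-error expected cost. The optimal quantum speedup for sorting is therefore $2\pi/\ln2\approx9.06$, twice the speedup for searching.

**Theorem 2 (ordered search).** Consider a sorted list of length $n$, with $n$ large.

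(a) For every fixed $p>0$, searching with success probability at least $p$ requires $\frac1\pi\ln n-O_p((\ln n)^{1/3})$ queries. Together with [CC], this shows that the leading constant is $1/\pi$ for every fixed error below 1.

(b) Exact searching requires $\frac1\pi\ln n+c(\ln n)^{1/3}$ queries, for an absolute constant $c>0$.

The sorting algorithm is asymptotic, and I count only comparisons. I do not determine the constant for exact sorting, where the algorithm must always succeed within a worst-case budget. I also do not prove an upper bound matching the second term in Theorem 2(b).

## 2. The discrete dilation symmetry

Kalvoda and Šťovíček [KS] diagonalize the Hilbert matrix and its relatives using a first-order difference operator $D$, a discrete analogue of the generator of dilations. The Hilbert matrix $(1/(j+k+1))_{j,k\ge0}$ becomes multiplication by $\pi/\cosh\pi\omega$, and so has norm $\pi$.

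For their parameters $(a,b,c)=(\frac12,\frac12,1)$, the operator is
$$(Df)_j=\tfrac12\bigl((j+1)f_{j+1}-jf_{j-1}\bigr).$$
On generating functions it is $\frac12((1-z^2)\partial_z-z)$. Use the same formula for all $j\in\mathbb Z$. The coupling between the sites $-1$ and $0$ vanishes, so $D$ commutes with multiplication by $\operatorname{sgn}(j+\frac12)$. This multiplication is exactly a comparison query.

For Theorem 2 we diagonalize $D$. For the sorting algorithm we use its formal null vector
$$(1-z^2)^{-1/2}=\sum_{j\ge0}\xi_jz^{2j},\qquad \xi_j=4^{-j}\binom{2j}{j}.$$
Squaring the series, and using Wallis's inequality, gives
$$\sum_{j=0}^d\xi_j\xi_{d-j}=1\quad(d\ge0),\qquad \xi_j^2\le\frac1{\pi j}\quad(j\ge1).\tag{1}$$

Childs and Lee [CL] used this sequence and its convolution identity to compute the adversary bound for one unknown key. We place it in the *difference* of two unknown keys. One comparison then makes optimal progress on both keys, but leaves a correlation between them. The main step is to show that this correlation becomes negligible when many keys are treated symmetrically.

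## 3. One comparison does the work of two

Suppose $K-1$ sorted pivots divide the line into $K$ cells. A block of $m$ further keys has cell labels $x\in[K]^m$, which we want to find. A query $q$ is of one of two kinds:

- key $i$ against pivot $a$, with $s_q(x)=\operatorname{sgn}(x_i-a-\frac12)$;
- key $i$ against key $j\ne i$, with $s_q(x)=\operatorname{sgn}(x_i-x_j)$.

If $s_q(x)\ne0$, it is the true outcome of the comparison. If $s_q(x)=0$, the labels do not determine the outcome. Let $Z_q$ be the diagonal matrix with entries $s_q(x)$, acting on $(\mathbb C^K)^{\otimes m}$.

**Definition.** A Hermitian matrix $\Delta$ has *cost at most $W$* if
$$\Delta=\sum_q(X_q-Z_qX_qZ_q),\qquad X_q\succeq0,\qquad\sum_q\operatorname{tr}X_q\le W,$$
where $X_q(x,x)=0$ whenever $s_q(x)=0$.

This is an average-case form of the dual adversary program; compare [BY]. Cost is subadditive and positively homogeneous. It does not increase when we permute the keys or tensor with a density matrix on further keys. A matrix of cost at most $W$ has zero diagonal and trace norm at most $2W$.

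For one key, every Hermitian $h$ with zero diagonal satisfies
$$\operatorname{cost}(h)\le\sum_{x<y}|h_{xy}|.\tag{2}$$
To see this, take for each $x<y$ a pivot separating them and the matrix
$$\frac12\begin{pmatrix}|h_{xy}|&h_{xy}\\ \overline{h_{xy}}&|h_{xy}|\end{pmatrix}$$
on the coordinates $x,y$. In particular, the difference of two density matrices with constant diagonal $1/K$ has cost at most $K$.

Put $\rho_0=J/K$ and $\rho_1=I/K$, where $J$ denotes an all-ones matrix. These are the normalized Gram matrices of an algorithm that knows nothing about a label and of one that knows the label.

**Lemma 1.** There is a two-key matrix $\Delta$ of cost at most $\frac1\pi\ln K+4$ whose two partial traces both equal $\rho_0-\rho_1$.

*Proof.* Let $\psi(x,y)=\xi_{|x-y|-1}$ for $x\ne y$, and let $\psi(x,x)=0$. Put $X=\psi\psi^*/(2K)$, and let $Z$ be the matrix of the comparison between the two keys. By (1),
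$$\operatorname{tr}X\le\sum_{j=0}^{K-2}\xi_j^2\le\frac1\pi\ln K+2.$$
For $x\le x'$, the $(x,x')$ entry of either partial trace of $X-ZXZ$ is
$$\frac1{2K}\sum_y\psi(x,y)\psi(x',y)\bigl(1-\operatorname{sgn}(x-y)\operatorname{sgn}(x'-y)\bigr)
=\frac1K\sum_{x<y<x'}\xi_{y-x-1}\xi_{x'-y-1}.$$
By (1), this is $1/K$ if $x'-x\ge2$ and is zero otherwise.

Let $h_{xx'}=1/K$ when $|x-x'|=1$, with all other entries zero. Then $h$ is traceless and has cost at most 1 by (2). Take
$$\Delta=X-ZXZ+h\otimes\rho_1+\rho_1\otimes h.\qquad\blacksquare$$

Write $\operatorname{Sym}$ for the average of a matrix over all permutations of its tensor factors. It increases neither cost nor trace norm.

The next lemma removes the unwanted correlation by adding noisy factors and symmetrizing. The idea is related to Lindeberg's replacement method and to Lami's blurring technique [L].

**Lemma 2.** There is a random density matrix $\sigma$ with constant diagonal $1/K$ and the following property. Let $\ell\ge1$ and $\tau=\mathbb E\,\sigma^{\otimes\ell}$. If a Hermitian two-key matrix $E$ has zero diagonal and both partial traces zero, then
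$$\|\operatorname{Sym}(E\otimes\tau)\|_1\le6K^{9/2}\ell^{-3/2}\|E\|_1.$$

*Proof.* Let $(A_\alpha)$ be a Hilbert–Schmidt orthonormal basis of the real space of Hermitian $K\times K$ matrices with zero diagonal. Put $r=1/(2K^2)$ and
$$\sigma=I/K+\sum_\alpha t_\alpha A_\alpha,$$
where the $t_\alpha$ are independent with density $w(t)=(r-|t|)_+/r^2$. The sum has norm at most $Kr$, so $\sigma\succeq I/(2K)$. Also $\int|w'|=4K^2$.

Let $F$ be Hermitian and traceless with $\|F\|_2=1$. Set
$$G=\operatorname{Sym}(F\otimes\sigma^{\otimes(\ell+1)})=\frac1{\ell+2}\sum_iG_i,$$
where $G_i$ has $F$ in position $i$ and $\sigma$ elsewhere. Let $\Sigma=\sigma^{\otimes(\ell+2)}$.

For $i\ne j$ we have $\operatorname{tr}(G_i\Sigma^{-1}G_j)=0$, because $\operatorname{tr}F=0$. For $i=j$ this trace is $\operatorname{tr}(F\sigma^{-1}F)\le2K$. Hence
$$\|G\|_1\le\|G\Sigma^{-1/2}\|_2\,\|\Sigma^{1/2}\|_2\le\sqrt{2K/(\ell+2)}.$$
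Moreover,
$$\partial G/\partial t_\alpha=(\ell+1)\operatorname{Sym}(A_\alpha\otimes F\otimes\sigma^{\otimes\ell}).$$
Take expectations and integrate by parts in $t_\alpha$. This gives
$$\|\operatorname{Sym}(A_\alpha\otimes F\otimes\tau)\|_1\le\frac{4K^2}{\ell+1}\sqrt{\frac{2K}{\ell+2}}\le6K^{5/2}\ell^{-3/2}.\tag{3}$$

Complete $(A_\alpha)$ to an orthonormal basis of all Hermitian matrices, using $I/\sqrt K$ and traceless diagonal matrices. Expand $E$ in the product basis. No term contains $I/\sqrt K$, because the partial traces vanish. No term has two diagonal factors, because the diagonal vanishes.

Thus (3) applies to every term, after exchanging its two factors if necessary. There are at most $K^4$ coefficients, so their absolute values sum to at most $K^2\|E\|_2\le K^2\|E\|_1$. ∎

From now on $K$ is sufficiently large, and
$$\ell=K^{16},\qquad k=K^{17},\qquad m=2k+\ell.$$

**Proposition 3.** We have $\rho_0^{\otimes m}-\rho_1^{\otimes m}=\Delta_m+\mathcal E$, where $\|\mathcal E\|_1\le K^{-2}$ and $\Delta_m$ has cost at most
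$$W=m\Bigl(\frac{\ln K}{2\pi}+3\Bigr).$$

*Proof.* Write $\rho_0^{\otimes m}-\rho_1^{\otimes m}$ as
$$\rho_0^{\otimes2k}\otimes(\rho_0^{\otimes\ell}-\tau)
+(\rho_0^{\otimes2k}-\rho_1^{\otimes2k})\otimes\tau
+\rho_1^{\otimes2k}\otimes(\tau-\rho_1^{\otimes\ell}).$$
The first and third terms each have cost at most $K\ell=k$. This follows by changing one factor at a time, using (2), and averaging over $\sigma$.

With $\Delta$ from Lemma 1, put $E=\rho_0^{\otimes2}-\rho_1^{\otimes2}-\Delta$. This matrix satisfies the hypotheses of Lemma 2, and $\|E\|_1=O(\ln K)$.

Telescope the middle term two factors at a time. Up to permutations of the keys, it is a sum of $k$ terms $(\Delta+E)\otimes\tau\otimes\omega_j$, where each $\omega_j$ is a density matrix.

Now apply $\operatorname{Sym}$, which fixes $\rho_0^{\otimes m}-\rho_1^{\otimes m}$. Let $\mathcal E$ be the sum of the terms containing $E$. Since
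$$\operatorname{Sym}(E\otimes\tau\otimes\omega_j)=\operatorname{Sym}\bigl(\operatorname{Sym}(E\otimes\tau)\otimes\omega_j\bigr),$$
Lemma 2 gives
$$\|\mathcal E\|_1\le6kK^{9/2}\ell^{-3/2}\|E\|_1=O(K^{-5/2}\ln K).$$
The remaining terms have total cost at most $2k+k(\frac1\pi\ln K+4)\le W$. ∎

## 4. From cost to comparisons

We must turn Proposition 3 into an algorithm without losing a constant factor. We first build an algorithm that runs for many rounds but rarely uses the oracle. Many copies of it will then share their oracle calls.

In each round, the algorithm applies the oracle on a fixed subspace $\mathcal L$ and the identity on its orthogonal complement. It then applies an input-independent unitary. The probability of being *active* in a round is the squared norm of the component in $\mathcal L$ at the start of that round.

**Lemma 4.** There is such an algorithm with $R=K^2m$ rounds and the following properties, for any input distribution with uniform labels $x\in[K]^m$.

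1. It outputs $x$ with probability at least $1-K^{-1/3}$.
2. Its average probabilities $p_t$ of being active satisfy $\sum_tp_t\le m(\frac{\ln K}{2\pi}+4)$.

*Proof.* We use the catalyst construction of Belovs and Yolcu [BY]. We add damping to control the activity when the catalyst is not supplied.

Let $X_q$ witness the cost of $\Delta_m$. Write $\mathcal E=\mathcal E_+-\mathcal E_-$ for the decomposition into positive and negative parts. Proposition 3 says that
$$J+K^m\mathcal E_-+K^m\sum_qZ_qX_qZ_q=I+K^m\mathcal E_++K^m\sum_qX_q.\tag{4}$$

Choose vectors $e_x,f_x\in\mathcal G$ and $v_{x,q}\in\mathcal L_q$, in finite-dimensional spaces, with respective Gram matrices $K^m\mathcal E_-$, $K^m\mathcal E_+$ and $K^mX_q$. Set
$$\mathcal H=\mathbb C|0\rangle\oplus\mathbb C^{[K]^m}\oplus\mathcal G,\qquad
\mathcal L=\bigoplus_q\mathcal L_q,\qquad v_x=\bigoplus_qv_{x,q},\qquad\phi_x=|x\rangle+f_x.$$
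Then $\mathbb E\|e_x\|^2\le K^{-2}$ and $\mathbb E\|v_x\|^2\le W$.

Let $O$ multiply $\mathcal L_q$ by the true outcome of comparison $q$. Since $v_{x,q}=0$ whenever $s_q(x)=0$, we have $Ov_x=\bigoplus_qs_q(x)v_{x,q}$ on every input with labels $x$.

Thus (4) is an equality between the Gram matrices of two families of vectors. There is consequently an input-independent unitary $U$ on $\mathcal H\oplus\mathcal L$ with
$$U\bigl((|0\rangle+e_x)\oplus Ov_x\bigr)=\phi_x\oplus v_x\quad\text{for all }x.\tag{5}$$

Put $\kappa=1/(Km)$ and $\lambda=1-\kappa$. The state space is the direct sum of $R$ copies of $\mathcal H$, the space $\mathcal L$, and $R$ spare copies of $\mathcal L$. Start with $|0\rangle/\sqrt R$ in each copy of $\mathcal H$ and zero elsewhere. In round $t=0,\dots,R-1$:

1. Apply $O$ on $\mathcal L$.
2. Apply $U$ on the sum of the $t$-th copy of $\mathcal H$ and $\mathcal L$.
3. Rotate $\mathcal L$ into the empty $t$-th spare copy, so that the component in $\mathcal L$ is multiplied by $\lambda$.

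Finally measure, and output $x$ if the result is $|x\rangle$ in any copy of $\mathcal H$.

Fix an input and drop the subscript $x$. Let $c_t/\sqrt R$ be the component in $\mathcal L$ before round $t$, so $c_0=0$. Write $U(|0\rangle\oplus Oc_t)=o_t\oplus d_t$, so $c_{t+1}=\lambda d_t$. Subtracting (5) and taking norms gives
$$\|o_t-\phi\|^2+\|d_t-v\|^2=\|e\|^2+\|c_t-v\|^2.$$
We also have the identity
$$\|\lambda d_t-v\|^2+\kappa\lambda\|d_t\|^2=\lambda\|d_t-v\|^2+\kappa\|v\|^2.$$
Since $\lambda\le1$ and $\lambda\|d_t\|^2\ge\|c_{t+1}\|^2$, these imply
$$\|o_t-\phi\|^2+\|c_{t+1}-v\|^2+\kappa\|c_{t+1}\|^2\le\|c_t-v\|^2+\|e\|^2+\kappa\|v\|^2.$$

Put $\eta=R^{-1}\sum_{t<R}\|o_t-\phi\|^2$. Sum the last inequality over $t$, divide by $R$, and average over inputs. As $p_t=\mathbb E\|c_t\|^2/R$, we obtain
$$\mathbb E\eta+\kappa\sum_tp_t\le K^{-2}+(\kappa+R^{-1})W.$$
Hence $\sum_tp_t\le m/K+(1+1/K)W$, which proves property 2.

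The same inequality gives $\mathbb E\eta=O(K^{-1}\ln K)$. Since $\langle x|\phi\rangle=1$, the success probability on a fixed input is
$$R^{-1}\sum_t|\langle x|o_t\rangle|^2\ge R^{-1}\sum_t(1-2\|o_t-\phi\|)\ge1-2\sqrt\eta.$$
Averaging proves property 1. ∎

**Lemma 5.** Suppose the pivots $z_a$ satisfy $|z_a-a/K|\le K^{-21}$ for $1\le a<K$. Take $B\ge K^5$ blocks of $m$ keys, all independent and uniform in $[0,1]$. There is an algorithm, depending only on $K$ and $B$, that makes at most
$$Bm\Bigl(\frac{\ln K}{2\pi}+6\Bigr)$$
comparisons and labels each given block correctly with probability at least $1-2K^{-1/3}$.

*Proof.* Let $p_t$ be the activity probabilities in Lemma 4 for the reference pivots $z_a=a/K$. For the actual pivots, the labels of a block are within total variation distance $mK^{-20}\le K^{-2}$ of uniform. Given the labels, the orders inside the cells are independent and uniform in both cases. So each activity probability, and the failure probability, changes by at most $K^{-2}$.

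Consider the ideal process that runs Lemma 4 on all blocks simultaneously, in separate registers. A basis state specifies which blocks are active and which comparison each of them requests. The required phase is the product of those outcomes.

In round $t$, serve only the first
$$M_t=\lfloor B(p_t+2K^{-2})\rfloor$$
active blocks. This takes $M_t$ oracle calls. For each $j\le M_t$, reversibly compute the request of the $j$-th active block, call the oracle, and uncompute the request. If there is no such block, use a null query. The total number of calls is at most $B(\sum_tp_t+2m)$, as required.

This operation agrees with the ideal one on the subspace with at most $M_t$ active blocks. In the ideal process, averaged over inputs, the number of active blocks in round $t$ is binomial with parameter at most $p_t+K^{-2}$. By Hoeffding's inequality, the average squared norm outside that subspace is at most $e^{-2BK^{-4}}\le e^{-2K}$.

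Telescoping over the rounds, the root-mean-square distance between the actual and ideal final states is at most $2Re^{-K}$. So each block fails with probability at most
$$K^{-1/3}+K^{-2}+2Re^{-K}\le2K^{-1/3}.\qquad\blacksquare$$

## 5. Proof of Theorem 1(a)

We use Lemma 5 inside a recursive samplesort [FM]. Assume $n$ is large. To sort a set of $N$ keys, use mergesort if $N\le(\ln n)^{400}$. Otherwise put $K=\lfloor N^{1/50}\rfloor$ and proceed as follows.

1. Shuffle the keys at random. Mergesort the first $K^{44}-1$. Take as pivots those of ranks $aK^{43}$ in this sample, for $1\le a<K$.
2. Divide the keys outside the sample into blocks of size $m$, and run Lemma 5. Locate the fewer than $m$ leftover keys by binary search.
3. Check each proposed label with at most two classical comparisons.
4. Locate every key with a wrong or missing label by binary search.
5. If every cell contains at most $2N/K$ keys, recurse on the cells. Otherwise mergesort all $N$ keys.

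The output is always correct. Call step 4 and the mergesort in step 5 *repairs*.

**Cost without repairs.** The number of blocks exceeds $K^5$, and steps 1–3 always cost at most $N(\frac{\ln K}{2\pi}+9)$. Charge this equally to the $N$ keys. Since $2N/K\le N^{0.99}$, the recursion has depth $O(\log\log n)$.

Suppose a key takes part in non-base calls of sizes $N_0=n,N_1,\dots,N_r$, with parameters $K_i$. Then $K_i\le2N_i/N_{i+1}$ for $i<r$, and $K_r\le N_r$. Therefore
$$\sum_i\ln K_i\le\ln n+r\ln2.$$
The base case costs $O(\log\log n)$ per key. So the total cost without repairs is always at most $\frac{n\ln n}{2\pi}+O(n\log\log n)$.

**Cost of repairs.** After shuffling, the relative order of the keys is uniform. The algorithm sees only this order, so we may analyze one call as if the keys were independent and uniform in $[0,1]$.

The pivot $z_a$ is then an order statistic with mean $a/K$ and variance at most $1/(4K^{44})$. By Chebyshev's inequality and a union bound, the hypothesis of Lemma 5 fails with probability at most $1/K$.

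Condition on a sample for which the hypothesis holds. The other keys remain independent and uniform. Each cell size has mean at most $1.5N/K$ and variance at most $N$. So some cell is too large with probability at most $4K^3/N\le1/K$.

By Lemma 5, the expected repair cost of this call is therefore $O(K^{-1/3}N\ln N)$. For large $n$ this is at most $N^{1-1/200}\le N/(\ln n)^2$.

Calls at the same depth involve disjoint sets of keys, so the expected total repair cost is $O(n/\log n)$. This proves the bound for the always-correct algorithm. For the worst-case bound, give up when the repair cost would exceed $n$. By Markov's inequality this has probability $O(1/\log n)$. ∎

## 6. Proof of Theorem 1(b)

We use the harmonic weights of [HNS] inside an exponential potential, in the spirit of Špalek's multiplicative adversary [Š]. Put $L=\ln n$. Consider an algorithm with $T\le nL$ comparisons, with all measurements deferred to the end.

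For $x\in[n]^n$, use the distinct keys $y_i=x_i+i/(n+1)$. Let $\psi_x^t$ be the state after $t$ comparisons, and put
$$\Psi_t=n^{-n/2}\sum_x|x\rangle\otimes\psi_x^t.$$

Let $\gamma$ be the $n\times n$ matrix with diagonal entries 2 and off-diagonal entries $1/|a-b|$. It is positive semidefinite, because its Toeplitz symbol $2-2\ln|1-e^{i\theta}|$ is positive. Its norm is $O(L)$. Its expectation in the uniform unit vector is $2H_n\ge2L$. Put $\Gamma=\sum_i\gamma_i$, where $\gamma_i$ acts on $x_i$.

**Effect of a comparison.** Let $Z$ be the diagonal matrix with entries $\operatorname{sgn}(y_i-y_j)$. For fixed $x_j$, this is a threshold function of $x_i$. So $Z\gamma_iZ-\gamma_i$ consists of two off-diagonal blocks. Up to reordering, each is $-2$ times a submatrix of the Hilbert matrix. Its norm is thus at most $2\pi$, and the same holds for $j$.

With $A=\gamma_i+\gamma_j$, we get $\|ZAZ-A\|\le4\pi$. Put $s=L^{-3}$. Taylor expansion gives
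$$e^{sA/2}Ze^{-sA}Ze^{sA/2}=I+s(A-ZAZ)+O(s^2L^2).$$
Tensoring with the other coordinates, we conclude that
$$Ze^{-s\Gamma}Z\preceq e^{4\pi s+O(s^2L^2)}e^{-s\Gamma}.$$

The oracle is block diagonal in the query register, and input-independent unitaries commute with $\Gamma$. Initially the expectation of $e^{-s\Gamma}$ is at most $(1-2sL+O(s^2L^2))^n$. Hence, for an absolute constant $C$,
$$\langle\Psi_T,e^{-s\Gamma}\Psi_T\rangle\le e^{-s(2nL-4\pi T-Cn)}.$$

Set $\Lambda=2nL-4\pi T-(C+1)n$. If $\Lambda\le0$, we are done. Otherwise let $Q$ be the spectral projection of $\Gamma$ onto $[\Lambda,\infty)$. Markov's inequality gives
$$\|(I-Q)\Psi_T\|^2\le e^{-sn}.\tag{6}$$

**Success probability.** For an ordering $\beta$, let $P_\beta$ project onto the inputs $x$ whose keys have that ordering. If one coordinate changes and the ordering is preserved, that key stays between its two neighbours. The gaps between consecutive values, including the two end gaps, sum to $n-1$. So there are at most $2n$ such changes in total.

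Every row sum of $P_\beta\Gamma P_\beta$ is therefore at most $4n$. Since $Q\preceq\Gamma/\Lambda$, we get $\|P_\beta Q\|^2\le4n/\Lambda$.

The success projection is $P=\sum_\beta P_\beta\otimes\Pi_\beta$, where the $\Pi_\beta$ are the orthogonal output projections. Thus $\|PQ\|^2\le4n/\Lambda$. Together with (6), this gives
$$\sqrt p\le\|P\Psi_T\|\le\sqrt{4n/\Lambda}+e^{-sn/2}.$$
For large $n$ it follows that $\Lambda\le16n/p$, so $T\ge nL/(2\pi)-O_p(n)$. ∎

## 7. Proof of Theorem 2

The input is now a position $x\in\{0,\dots,n-1\}$. On each value of the query register, the oracle acts as the identity or as $\pm\operatorname{sgn}(x-a+\frac12)$ for some integer $a$.

Let $\psi_x^t$ be the state after $t$ queries, and put
$$\Phi_t(\theta)=n^{-1/2}\sum_{x=0}^{n-1}e^{ix\theta}\psi_x^t.$$
Give $\theta$ the probability law $\|\Phi_t(\theta)\|^2\,d\theta/2\pi$. Let $Y_t=\ln|\tan(\theta/2)|$, and let $r_t$ be its density. Input-independent unitaries do not change $r_t$. Uniform $\theta$ corresponds to the density $1/(\pi\cosh u)$.

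Initially $\|\Phi_0\|^2$ is the Fejér kernel, which is at most $\min\{n,1/(n\sin^2(\theta/2))\}$. Hence $r_0(u)\le\frac2\pi e^{-|u+\ln n|}$, and
$$\mathbb EY_0=-\ln n+O(1),\qquad\mathbb Ee^{2sY_0}\le2n^{-2s}\quad(0\le s\le\tfrac14).\tag{7}$$

Carolan and Childs used continuous dilations and the Mellin transform to analyze their zero-error algorithm. The discrete symmetry gives the following constraints on every algorithm.

**Lemma 6.** Put $\chi(v)=1/(2\cosh(v/2))$. For $|s|\le\frac14$ and $|t'-t|=1$,
$$\mathbb Ee^{2sY_{t'}}\le e^{2\pi|s|+O(|s|^3)}\,\mathbb Ee^{2sY_t}.\tag{8}$$
Moreover, with $f=\sqrt{r_t}$,
$$\mathbb EY_{t+1}-\mathbb EY_t\le\pi-\frac12\int_{\mathbb R}\chi(v)\|f-f(\cdot+v)\|_2^2\,dv.\tag{9}$$

*Proof.* First consider $S=\operatorname{sgn}(x+\frac12)$, acting on the coefficients of a Laurent polynomial $\varphi(z)$. Apply the unitary Cayley transform
$$F(y)=\frac1{\sqrt\pi(1-iy)}\,\varphi\Bigl(\frac{1+iy}{1-iy}\Bigr),\qquad y=\tan(\theta/2).$$
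It turns $D$ into $-(y\partial_y+\frac12)$. It also maps the Hardy space of the disc onto that of the upper half-plane, so
$$SF(y)=\frac i\pi\,\mathrm{p.v.}\!\int\frac{F(y')}{y-y'}\,dy'.$$

Make the further unitary change of variables
$$g_\pm(u)=e^{u/2}\bigl(F(e^u)\pm F(-e^u)\bigr)/\sqrt2.$$
These functions are smooth and $O(e^{-|u|/2})$, so the moments below are finite. The variable $\ln|\tan(\theta/2)|$ is now $u$. Substitution shows that $(Sg)_\mp$ is the convolution of $g_\pm$ with the principal-value kernel $ie^{\pm v/2}/(\pi\sinh v)$.

For $|\operatorname{Re}\alpha|<1$ we have the classical integral
$$\mathrm{p.v.}\!\int_{\mathbb R}\frac{e^{\alpha v}}{\sinh v}\,dv=\pi\tan\frac{\pi\alpha}2.$$
So $e^{su}Se^{-su}$ exchanges the two components and has Fourier multipliers
$$m_{\pm,s}(\omega)=i\tan\tfrac\pi2\bigl(s\pm\tfrac12-i\omega\bigr).$$
They satisfy
$$|m_{\pm,s}(\omega)|^2=\frac{\cosh\pi\omega\pm\sin\pi s}{\cosh\pi\omega\mp\sin\pi s}
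\le\frac{1+\sin\pi|s|}{1-\sin\pi|s|}=e^{2\pi|s|+O(|s|^3)}.$$

Multiplication by $u$ becomes $i\partial_\omega$. Therefore $SuS-u$ acts on $g_\pm$ with multiplier
$$i\,m_{\pm,0}'/m_{\pm,0}=\pm\pi/\cosh\pi\omega.$$
Up to sign, this is the spectral function of the Hilbert matrix. In the variable $u$ it is convolution with $\pm\chi$.

A general query is a direct sum of identities and translates of $\pm S$. Translation multiplies $\varphi$ by a power of $z$, so it preserves the density of $u$. Summing the multiplier bound over the query and workspace coordinates proves (8) for $t'=t+1$. The reverse direction follows because the query is an involution.

Summing the formula for $SuS-u$ over the same coordinates and using Cauchy–Schwarz gives
$$\mathbb EY_{t+1}-\mathbb EY_t\le\iint\chi(u-u')f(u)f(u')\,du\,du'.$$
Since $\int\chi=\pi$ and $\|f\|_2=1$, this is (9). ∎

For the rest of the proof, put $w=(\ln n)^{1/3}$ and $s=1/w$. Let $T$ be the number of queries. We may assume $\pi T\le\ln n+w$, since otherwise both claims hold. Then $s^3T=O(1)$.

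**Proof of (a).** Let $\Pi_x$ be the output projections. Fourier inversion and Cauchy–Schwarz give
$$\frac1n\|\Pi_x\psi_x^T\|^2\le
\int|\tan\tfrac\theta2|^{-2s}\frac{d\theta}{2\pi}\cdot
\int|\tan\tfrac\theta2|^{2s}\|\Pi_x\Phi_T(\theta)\|^2\frac{d\theta}{2\pi}.$$
The first integral equals $\sec\pi s\le\sqrt2$. Sum over $x$ and apply (7) and (8):
$$p\le\sqrt2\,\mathbb Ee^{2sY_T}\le Ce^{2s(\pi T-\ln n)}.$$
Hence $\pi T\ge\ln n-\frac w2\ln(C/p)$. ∎

**Proof of (b).** For an exact algorithm the final states are orthonormal, so $r_T(u)=1/(\pi\cosh u)$. In particular, $\mathbb EY_T=0$ and $\mathbb Ee^{-2sY_T}\le\sqrt2$.

Put $b_t=\pi t-\ln n$. Apply (8) forwards from time 0 and backwards from time $T$. This gives
$$\mathbb Ee^{2s(Y_t-b_t)}\le C,\qquad
\mathbb Ee^{-2s(Y_t-b_t)}\le Ce^{2s(\pi T-\ln n)}\le Ce^2.$$
By Markov's inequality, every $r_t$ has mass at least $3/4$ in an interval of length $C'w$, for an absolute constant $C'$.

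Let $f=\sqrt{r_t}$, $j=\lceil C'w\rceil$ and $v\in[1,2]$. On that interval, $f$ has norm at least $\sqrt3/2$, while $f(\cdot+jv)$ has norm at most $1/2$. By the triangle inequality,
$$j\,\|f-f(\cdot+v)\|_2\ge\|f-f(\cdot+jv)\|_2\ge\tfrac13.$$
So (9) gives $\mathbb EY_{t+1}-\mathbb EY_t\le\pi-c_1/w^2$, with an absolute constant $c_1>0$. Summing over $t$ and using (7),
$$\ln n-O(1)\le T(\pi-c_1/w^2).$$
Since $\ln n=w^3$, this implies $\pi T\ge\ln n+c_1w/\pi-O(1)$. ∎
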